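\documentclass[onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\allowdisplaybreaks[1]

\begin{document}
\title{Exact Thresholds for the Undecidability of\\ Network Coding and Index Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine where undecidability begins in network coding and in index
coding. Fix the number $k$ of messages and a rational rate $r>0$. Whether a
network has coding capacity at least $r$ is undecidable if $(k-1)r>1$, and is
decidable in polynomial time otherwise. Solvability is undecidable exactly when
$k\ge3$. Whether an undirected graph has index coding broadcast rate at most $r$
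is undecidable for every rational $r>2$, which complements the known polynomial
time algorithm for $r\le2$. The proofs combine a reduction from the word problem
with a construction that embeds a configuration of arbitrary rank in one of any
prescribed rational rank greater than two.
\end{abstract}

\begin{IEEEkeywords}
Network coding, coding capacity, index coding, broadcast rate, almost entropic
polymatroids, undecidability.
\end{IEEEkeywords}

\section{Introduction}

In network coding \cite{acly,lyc}, messages travel through a network whose nodes
may compute arbitrary functions of what they receive. For one message, the
capacity is a minimum cut. For two messages, each as long as the signal on an
edge, solvability is also well understood and can be tested efficiently
\cite{wangshroff,song}. In contrast, Li \cite{li} proved that solvability is
undecidable in general. His networks have six messages. General network coding
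problems can be simulated with two messages \cite{changrant,kamath}, but the
rates in these simulations grow with the instance.

The situation in index coding \cite{baryossef} is similar. Blasiak, Kleinberg
and Lubetzky \cite{bkl} gave a polynomial time test for broadcast rate two. Li
\cite{li} deduced the undecidability of index coding from that of network
coding, and Chen \cite{chen} proved that one cannot decide whether a given index
code can be improved. In both results the rate in question depends on the
instance, and the side information is not required to be symmetric.

Several related problems are now known to be undecidable. They include the
recognition of entropic matroids, by K\"uhne and Yashfe \cite{ky}, the
recognition of almost entropic matroids, by Yashfe \cite{yashfe}, and the
validity of unconditional information inequalities \cite{chen,dioph}.

In this paper, we locate the boundary between the decidable and the undecidable
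cases of both coding problems. For networks with $k$ messages and a fixed
rational $r>0$, the question whether the coding capacity is at least $r$ is
\[
\text{undecidable if }(k-1)r>1,\qquad
\text{decidable in polynomial time if }(k-1)r\le1
\]
(Theorem \ref{thm:net}). The theorem also covers exact solvability, where it
lowers the number of messages from six to the optimal value three (Corollary
\ref{cor:solv}). For index coding, the question whether the broadcast rate is at
most $r$ is undecidable for every rational $r>2$, even for undirected side
information graphs (Theorem \ref{thm:index}). In each undecidable case, no
algorithm can separate the instances that have an exact linear code from those
in which nonlinear codes cannot even approach the rate.

Section \ref{sec:net} states the theorem on networks and proves its decidable
half. Section \ref{sec:word} encodes the word problem in a configuration of rank
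nine, and Section \ref{sec:rank} shows how to lower the rank. The networks are
constructed in Section \ref{sec:hard}, and the graphs in Section
\ref{sec:index}.

\begin{rem}
Section \ref{sec:word} adapts known ideas. Group elements are represented as in
\cite{li,ky}, the fact that almost entropic representations respect the word
problem is due to Yashfe \cite{yashfe}, and our short proof of the version we
need uses a Markov chain of copies, following Chen \cite{chen}. The decidable
case extends the region method of \cite{song}. The chains in Section
\ref{sec:rank} are related to the almost alternating cycles of \cite{bkl} and
the alignment arguments of \cite{maleki}. In Section \ref{sec:index}, the
dualization follows \cite{rouayheb}, and the use of orthogonality is in the
spirit of Kochen and Specker \cite{ks}. The main new steps are Propositions
\ref{prop:easy}, \ref{prop:rank}, \ref{prop:onetwo}, \ref{prop:frac} and
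\ref{prop:orth}.
\end{rem}

\begin{rem}
Our theorems concern exact thresholds. The reductions give no computable gap
between the two kinds of instances, so we make no claim about approximation. We
also do not classify vectors of unequal rates, although Proposition
\ref{prop:onetwo} settles the rate pair $(1,2)$.
\end{rem}

\subsection*{Notations}

A polymatroid is a monotone submodular function $f$ on the subsets of a finite
set, with $f(\emptyset)=0$. Unions are written by juxtaposition, and
$f(S|T)=f(ST)-f(T)$. We write $S\preceq T$ if $f(S|T)=0$. A set is
\emph{independent} if $f(S)=|S|$ for each of its subsets $S$. A polymatroid is
\emph{almost entropic} if it is a limit of entropy functions of finite random
variables. These polymatroids form a closed convex cone \cite{zy}. Hence they
are preserved by scaling, by restriction, and by the contraction
$f\mapsto f(\cdot|T)$, since a conditional entropy function is an average of
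entropy functions.

Dimensions of vector spaces are measured in multiples of a unit $n$. Taking
direct sums of copies replaces $n$ by any multiple, so we may assume that all
rational dimensions below occur. Over an infinite field, given subspaces $P$ and
$W$, a generic subspace $G\subseteq P$ of dimension $t$ satisfies
\begin{equation}
\dim(G+W)=\min\{t+\dim W,\;\dim(P+W)\}.\label{eq:generic}
\end{equation}
Finitely many conditions of this kind can be met at once.

\section{Network Coding}\label{sec:net}

A network is a finite directed acyclic multigraph with messages
$M_1,\ldots,M_k$. Each node has access to some messages and demands some
messages. The \emph{inputs} of a node are its incoming edges and its accessible
messages. Its \emph{outputs} are its outgoing edges and its demanded messages.

In an $(m,n)$ code over a finite alphabet with at least two letters, each
message consists of $m$ symbols, each edge carries $n$ symbols, and the outputs
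of each node are functions of its inputs. The rate is $m/n$, and the
\emph{coding capacity} is the supremum of the rates of all codes \cite{dfz}. The
network is \emph{solvable} if it has a $(1,1)$ code over some alphabet, or
equivalently a code of rate $1$. Access to a message can be replaced by
sufficiently many parallel edges from a single source of that message, so this
choice of model does not affect the results.

\begin{thm}\label{thm:net}
Fix an integer $k\ge1$ and a rational $r>0$, and consider networks with $k$
messages.
\begin{enumerate}
\item If $(k-1)r\le1$, one can decide in polynomial time whether the coding
capacity is at least $r$. When it is, there is a linear code of rate $r$ over
every finite field.
\item If $(k-1)r>1$, this problem is undecidable. Moreover, no algorithm that
always halts accepts all networks having a linear code of rate $r$ over every
finite field, and rejects all networks of coding capacity less than $r$.
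\end{enumerate}
\end{thm}

Taking $r=1$ gives the following.

\begin{cor}\label{cor:solv}
Solvability of networks with $k$ messages is undecidable for every $k\ge3$, and
is decidable in polynomial time for $k\le2$.
\end{cor}

\subsection{Entropic and Linear Solutions}

An \emph{entropic solution} with rates $(R_1,\ldots,R_k)$ is an almost entropic
polymatroid $h$ on the messages and edges such that
$h(\{M_j\}_{j\in J})=\sum_{j\in J}R_j$ for all $J$, $h(e)\le1$ for all edges
$e$, and $\text{outputs}\preceq\text{inputs}$ at every node. If all $R_j=r$, we
say that the rate is $r$.

Coding capacity at least $r$ implies an entropic solution of rate $r$. Indeed,
by repeating codes and fixing some message symbols, we obtain codes with
$m/n\to r$. Take independent uniform messages, divide all entropies by the
logarithm of the number of possible signals on an edge, and pass to a convergent
subsequence.

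A \emph{linear solution} over a field consists of a space of linear forms that
is a direct sum of subspaces of dimensions $R_1,\ldots,R_k$, one for each
message, and a subspace of dimension at most $1$ for each edge. The outputs of
each node must lie in the sum of its inputs. A linear solution over the
algebraic closure of a finite field $\mathbb F$ is defined over a finite
extension. Restriction of scalars turns it into a linear code over $\mathbb F$.
It therefore suffices to construct linear solutions over infinite fields.

\subsection{The Decidable Case}

Assume $(k-1)r\le1$. If $kr\le1$, an edge can carry all the messages, and we
only have to check that each demanded message can reach the node demanding it.
So let
\[
\kappa=kr-1\in(0,r].
\]
For an edge $e$, let $\cl(e)$ be the smallest set of edges and messages that
contains $e$, and contains the outputs of a node whenever it contains all its
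inputs. Put $J_e=\{j:M_j\notin\cl(e)\}$. A node \emph{needs} $j$ if it demands
$M_j$ or has an outgoing edge $e$ with $j\notin J_e$. Let $\mathcal N_j$ be the
flow network whose sources are the nodes with access to $M_j$, and in which $e$
has capacity $r-\kappa$ if $J_e=\{j\}$ and infinite capacity otherwise. Consider
the condition
\begin{equation}
\text{all }J_e\text{ are nonempty, and each node that needs }j
\text{ can receive a flow of value }r\text{ in }\mathcal N_j.\label{eq:test}
\end{equation}
It can be checked in polynomial time, so the next proposition proves Theorem
\ref{thm:net}.1.

\begin{prop}\label{prop:easy}
An entropic solution of rate $r$ implies \eqref{eq:test}. Conversely,
\eqref{eq:test} implies a linear solution of rate $r$ over every infinite field.
\end{prop}

\begin{IEEEproof}
In an entropic solution we have $\cl(e)\preceq e$. Since $kr>1$, this gives
$J_e\ne\emptyset$. If $J_e=\{j\}$, then $e$ has rank at most
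$1-(k-1)r=r-\kappa$ given all messages other than $M_j$. The inputs of a node
that needs $j$ determine $M_j$. The cut-set bound, conditioned on the other
messages, now gives \eqref{eq:test}.

For the converse we work with kernels. Identify $M_j$ with its space of values,
of dimension $r$, and write $M_J=\bigoplus_{j\in J}M_j$. By the multicast
theorem \cite{lyc}, $\mathcal N_j$ has a linear code that delivers $M_j$ to all
nodes needing $j$. We may assume that edges of infinite capacity forward
everything known at their tails. Let $L_j(v),L_j(e)\subseteq M_j$ be the kernels
of what a node $v$ and an edge $e$ know in this code. Then $L_j(v)=0$ if $v$
needs $j$. If $e$ leaves $v$, then $L_j(e)=L_j(v)$ unless $J_e=\{j\}$, in which
case $L_j(e)\supseteq L_j(v)$ has dimension at least $\kappa$.

Each edge $e$ will send the vector of all messages modulo a subspace $K(e)$ of
dimension at least $\kappa$. An accessible message $M_j$ has kernel
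$\bigoplus_{i\ne j}M_i$, and $K(v)$ is the intersection of the kernels of the
inputs of $v$. We define the kernels in topological order, designating some
edges as \emph{leaders}. We maintain $K(\cdot)\cap M_j=L_j(\cdot)$, and that
each kernel has one of the following types.
\begin{itemize}
\item[(a)] It is contained in a single $M_j$.
\item[(b)] It equals $M_J$ with $|J|\ge2$, where $J$ indexes exactly the
messages that cannot reach the node or input in question.
\item[(c)] It equals $K(e_0)$ for a leader $e_0$, and $\cl(e_0)$ contains the
edge in question, or all inputs of the node in question.
\end{itemize}
Leaders will satisfy $K(e_0)\subseteq M_{J_{e_0}}$ and $\dim K(e_0)=\kappa$. In
addition, the intersection of $K(e_0)$ with the kernel of another leader, or
with $M_J$ for $J\not\supseteq J_{e_0}$, will have type (a).

Suppose the inputs of $v$ have been treated. If one has type (a), so does
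$K(v)$. If all have type (b), then $K(v)$ has type (a) or (b). Otherwise some
input has type (c), with leader $e_0$. Then $K(v)$ has type (a), unless each
input has type (c) with the same leader or type (b) with $J\supseteq J_{e_0}$.
An input of the latter kind is reached only by messages in $\cl(e_0)$, so it
lies in $\cl(e_0)$. In that case $K(v)$ has type (c).

If $v$ needs $j$, then all vectors in $K(v)$ have zero component in $M_j$. For
type (a) this follows from $L_j(v)=0$. For type (b) it holds because $M_j$
reaches $v$. For type (c), the set $\cl(e_0)$ contains all outputs of $v$ and
the closures of its outgoing edges, so $j\notin J_{e_0}$. Thus $v$ can decode
its demands, and $K(v)\subseteq M_{J_e}$ for every edge $e$ leaving $v$.

For such an edge, set $K(e)=L_j(e)$ if $J_e=\{j\}$. If $|J_e|\ge2$ and
$\dim K(v)\ge\kappa$, set $K(e)=K(v)$. Both choices contain $K(v)$ and preserve
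the invariants. In the remaining case $K(v)$ has type (a). Make $e$ a leader,
and set $K(e)=K(v)\oplus G$, where $G\subseteq M_{J_e}$ is generic of dimension
$\kappa-\dim K(v)$.

Let $W$ be the kernel of an earlier leader, or $M_J$ with
$J\not\supseteq J_e$. In both cases $W\cap M_{J_e}$ has codimension at least
$r\ge\kappa$ in $M_{J_e}$. By \eqref{eq:generic}, $G\cap(W+K(v))=0$. Hence
$K(e)\cap W=K(v)\cap W$. This proves the intersection property of leaders, and
taking $W=M_j$ gives $K(e)\cap M_j=L_j(e)$.
\end{IEEEproof}

\section{Reduction from the Word Problem}\label{sec:word}

\subsection{Positive and Negative Instances}

An \emph{instance} is a finite presentation of a group $\mathcal G$ together
with a word $x$. It is \emph{positive} if $x$ is nontrivial in some finite
quotient of $\mathcal G$, and \emph{negative} if $x$ is trivial in $\mathcal G$.
We use a theorem of Kharlampovich, Myasnikov and Sapir \cite{kms}: for every
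computable function $\tau$, there is a finitely presented residually finite
group whose word problem cannot be solved in time $O(\tau)$.

\begin{prop}\label{prop:insep}
No algorithm that always halts accepts all positive instances and rejects all
negative instances.
\end{prop}

\begin{IEEEproof}
Otherwise let $\tau_0(n)$ be its maximum running time on inputs of length at
most $n$. This function is computable. Every instance in a residually finite
group is positive or negative. So the word problem of every finitely presented
residually finite group could be solved in time $O(n^2+\tau_0(n^2))$,
contradicting \cite{kms}.
\end{IEEEproof}

Let $\Sigma$ consist of a symbol $\one$, the generators, their inverses, and a
symbol for each prefix of a relator or of $x$. We can compute a set
$\mathcal T\subseteq\Sigma^3$, containing all $(s,\one,s)$ and $(\one,s,s)$,
such that the relations $st=u$ for $(s,t,u)\in\mathcal T$ present $\mathcal G$
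as a semigroup. We regard $x$ as a symbol in $\Sigma$.

A \emph{move} replaces two adjacent symbols $st$ by $s't'$, where $(s,t,u)$ and
$(s',t',u)$ lie in $\mathcal T$ for some $u$. Moves can slide $\one$ past any
symbol and can interchange $st$ with $u\one$. Padding a derivation with copies
of $\one$ shows that, for a negative instance, moves connect the words
$x\one^{L-1}$ and $\one^L$ for some $L\ge2$.

\subsection{A Configuration of Rank Nine}

For $i\in\mathbb Z/3$ and $s\in\Sigma$, take disjoint three-element sets $A_i$,
$U_{i,s}$, $W_{i,s}$ and a further element $Q_i$. For all $i$, $s$ and
$(s,t,u)\in\mathcal T$, consider the conditions
\begin{gather}
U_{i,s}\preceq A_iA_{i+1},\quad W_{i,s}\preceq A_iA_{i+2},\quad
Q_i\preceq A_i,\quad A_{i+1}\preceq A_iU_{i,s},\label{eq:c1}\\
W_{i,u}\preceq U_{i,s}U_{i+1,t},\qquad
U_{i+1,t}\preceq U_{i,s}W_{i,u},\label{eq:c2}\\
Q_{i+1}\preceq Q_iU_{i,\one},\qquad Q_i\preceq Q_{i+1}U_{i,\one}.\label{eq:c3}
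\end{gather}
Let $\mathcal I$ consist of all the right hand sides, together with
$A_0A_1A_2$, $Q_0Q_1U_{0,x}$ and $\emptyset$. Enlarge each $I\in\mathcal I$ to a
nine-element set $B_I$ using new elements of its own, and let $E$ be the
resulting ground set. Every element of $E$ lies in some $B_I$ and lies outside
another.

A polymatroid $h$ on $E$ \emph{realizes the configuration} if $h(E)=9$, all
$B_I$ are independent, and \eqref{eq:c1}--\eqref{eq:c3} hold. We also read these
conditions as a list of statements $v\preceq I$ with $v\in E$ and
$I\in\mathcal I$.

\begin{prop}\label{prop:pos}
For a positive instance and any field $\mathbb K$, the configuration is realized
by linear maps $\pi_v:\mathbb K^{9n}\to\mathbb K^n$ for some $n$, the rank of a
set being the joint rank of its maps divided by $n$. For $\mathbb K=\mathbb R$,
the linear maps expressing each $\pi_v$ in terms of $(\pi_u)_{u\in B_I}$ can be
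taken to have norm at most an absolute constant $\Lambda\in\mathbb Z_{>0}$.
\end{prop}

\begin{IEEEproof}
Take a quotient of order $n$ in which $x$ is nontrivial. Let it act on three
copies of itself by right multiplication, with $3n\times3n$ permutation matrices
$\rho(s)$. Each cycle of $x$ has length $l\ge2$, and $\lfloor l/2\rfloor\ge
l/3$. So there is a set $\Omega$ of $n$ coordinates disjoint from
$\Omega x^{-1}$. Let $A_0,A_1,A_2$ range over row vectors in $\mathbb K^{3n}$,
and put
\[
U_{i,s}=A_{i+1}-A_i\rho(s),\qquad W_{i,s}=A_{i+2}-A_i\rho(s),\qquad
Q_i=A_i|_\Omega.
\]
Each vector of length $3n$ is split into three parts. Conditions \eqref{eq:c1}
and \eqref{eq:c3} are immediate, and \eqref{eq:c2} follows from
$W_{i,u}=U_{i+1,t}+U_{i,s}\rho(t)$.

Each $I\in\mathcal I$ can be completed to a basis by coordinates of the $A_i$.
For the sets in \eqref{eq:c2}, add $A_i$. For $Q_0Q_1U_{0,x}$, these variables
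give $A_0$ on $\Omega$ and on $\Omega x^{-1}$, and we add $A_2$ and the other
$n$ coordinates of $A_0$. For the sets in \eqref{eq:c3}, add $A_{i+2}$ and the
coordinates outside $\Omega$ of $A_i$ or $A_{i+1}$, respectively. The remaining
cases are clear. In every case, each $A_i$ is a sum of boundedly many basis
variables multiplied by signed partial permutation matrices. This gives the norm
bound.
\end{IEEEproof}

\begin{prop}\label{prop:neg}
For a negative instance, no almost entropic polymatroid realizes the
configuration.
\end{prop}

\begin{IEEEproof}
Suppose $h$ does, and let $L$ be as above. We unroll the index $i$ from
$\mathbb Z/3$ to $\{0,\ldots,L\}$. Write
$P_j=(A_j,A_{j+1},Q_j,Q_{j+1},(U_{j,s})_s)$.

Given a distribution whose entropy function is close to $h$, sample $P_0$ from
it. For $j=0,\ldots,L-2$, sample
$(A_{j+2},Q_{j+2},(U_{j+1,s})_s,(W_{j,s})_s)$ from its conditional law given
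$P_j$, reading indices modulo $3$, and do so conditionally independently of the
other earlier variables. Each tuple $(P_j,P_{j+1},(W_{j,s})_s)$ then has its
original law. A subsequential limit gives a polymatroid $\tilde h$ that agrees
with $h$ on each of these tuples. Given all earlier variables, $A_{j+2}$ has
rank $h(A_{j+2}|P_j)=3$. Hence $A_0A_1\cdots A_L$ is independent.

For a word $w=w_0\cdots w_{L-1}$, define
\[
\varphi(w)=\tilde h(Q_0\,Q_L\,U_{0,w_0}\cdots U_{L-1,w_{L-1}}).
\]
Suppose $(w_j,w_{j+1},u)\in\mathcal T$, and let $Z$ be the set in this formula
with $U_{j,w_j}$ and $U_{j+1,w_{j+1}}$ removed. By \eqref{eq:c2},
$\varphi(w)=\tilde h(ZW_{j,u}U_{j,w_j})$. By \eqref{eq:c1}, $ZW_{j,u}$ is
determined by the $A_i$ with $i\ne j+1$, and $U_{j,w_j}$ still has rank $3$
given these. Thus
\[
\varphi(w)=3+\tilde h(ZW_{j,u}).
\]
It follows that moves preserve $\varphi$.

By \eqref{eq:c3}, $Q_L$ is redundant in $\varphi(\one^L)$, so
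$\varphi(\one^L)\le3L+1$. In $\varphi(x\one^{L-1})$, condition \eqref{eq:c3}
lets us adjoin $Q_1$. The set $Q_0Q_1U_{0,x}$ has rank $5$ and is determined by
$A_0A_1$. Each later $U_{j,\one}$ has rank $3$ given $A_0\cdots A_j$. Therefore
$\varphi(x\one^{L-1})\ge3L+2$, a contradiction.
\end{IEEEproof}

\section{Lowering the Rank}\label{sec:rank}

\subsection{Interference Systems}

A \emph{system} $\cS$ is a finite set $E$ with a list of pairs $(v,T)$, where
$v\in E$ and $T\subseteq E\setminus v$. We always include the pairs
$(v,\emptyset)$. A polymatroid $f$ \emph{solves $\cS$ in rank $d$} if
\[
f(E)\le d,\qquad f(v|T)\ge1\ \text{ for every pair }(v,T).
\]
A \emph{linear solution} in rank $d$ consists of subspaces $V_v$ of dimension
$1$ in a space of dimension $d$, with $V_v\cap V_T=0$ for every pair, where
$V_T=\sum_{t\in T}V_t$. It is \emph{orthogonal} if the space is Euclidean and
$V_v\perp V_T$ for every pair.

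Let $d$ be an integer and $I$ a set of at most $d$ elements. We
\emph{enforce $v\preceq I$ in rank $d$} by completing $I$ with auxiliary
elements to a set $B$ of size $d$, and adding the pairs
\begin{equation}
(u,B\setminus u)\quad(u\in B),\qquad\qquad
(u,(B\setminus u)\cup v)\quad(u\in B\setminus I).\label{eq:enforce}
\end{equation}
For $S\subseteq B$, the first pairs give $f(S)\ge|S|$ and $f(B|S)\ge d-|S|$. So
$B$ is independent in every solution of rank $d$. The second pairs give
$f(Iv)\le d-|B\setminus I|=|I|$, that is, $v\preceq I$. Conversely, suppose the
subspaces indexed by $I$ are linearly independent (or mutually orthogonal) and
$V_v\subseteq V_I$. Completing them to a direct (or orthogonal) decomposition
satisfies \eqref{eq:enforce}.

\subsection{The Tree Construction}

\begin{prop}\label{prop:rank}
From a system $\cS$ on $E$, an integer $b\ge1$ and a rational $r>2$, one can
compute a system $\cS'$ with the following properties.
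\begin{enumerate}
\item A linear solution of $\cS$ in rank $b$ gives a linear solution of $\cS'$
in rank $r$ over the same field. The same holds for orthogonal solutions.
\item If $f$ solves $\cS'$ in rank $r$, there are distinct elements $a$ and
$x_v$ $(v\in E)$, and a number $\eta>0$, such that $S\mapsto f(x_S|a)/\eta$
solves $\cS$ in rank $b$. Here $x_S=\{x_v:v\in S\}$.
\end{enumerate}
\end{prop}

\begin{IEEEproof}
We can pad a system by a new element $v$ with the pair $(v,E)$. Solutions of the
padded system in rank $d+1$ restrict to solutions in rank $d$, and linear or
orthogonal solutions extend by a new summand. By padding $\cS'$ at the end, we
may assume $r=2+\varepsilon$ with $\varepsilon=p/q\in(0,1]$ in lowest terms. By
padding $\cS$, we may assume $p\mid b$. Put
\[
m=b/\varepsilon\in\mathbb Z,\qquad\eta=1/m.
\]

To treat both kinds of solutions together, say that $W$ is \emph{clear} of $P$
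if $W\cap P=0$ in the linear case, and if $W\perp P$ in the orthogonal case. If
$\dim P\le1+\varepsilon$, a subspace of dimension at most $1$ that is clear of
$P$ extends to such a subspace of any larger dimension up to $1$.

The operation $\mathrm{flat}(T)$ adds a new element $z$ with the pair $(z,T)$.
It forces $f(T)\le1+\varepsilon$, and hence $f(T|a)\le\varepsilon$ for
$a\in T$. Its pair can be satisfied whenever $\dim V_T\le1+\varepsilon$.

\emph{Step 1: fractional distances.}
For $0\le j<q$, let $s_j$ be the fractional part of $j\varepsilon$. We define an
operation producing from an element $a$ an element $y=N_j(a)$, such that
\begin{itemize}
\item every solution in rank $r$ has $f(y|a)\le s_j$;
\item the added pairs can be satisfied for any $V_a,V_y$ with
$\dim(V_a+V_y)\le1+s_j$.
\end{itemize}
Let $N_0(a)=a$. For $j\ge1$ the element $y$ is new, and there are two cases.

If $s_j=s_{j-1}+\varepsilon$, let $y'=N_{j-1}(a)$ and add
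$\mathrm{flat}(y'y)$. Then $f(y|a)\le f(y'|a)+f(y|y')\le s_j$. A suitable
$V_{y'}$ is found by passing from $V_a$ to $V_y$ one basis vector at a time,
keeping their intersection fixed.

If $s_j=s_{j-1}+\varepsilon-1$, add a new element $c$, the operation
$\mathrm{flat}(ayc)$, and the pair $(N_{j-1}(c),\{a,y\})$. Then
$f(c|ay)\ge1-s_{j-1}$, so $f(y|a)\le\varepsilon-1+s_{j-1}=s_j$. For the
converse, let $V_c$ be the sum of a subspace of $V_a$ of dimension $s_{j-1}$ and
a subspace $W$ of dimension $1-s_{j-1}$ clear of $V_a+V_y$. Then
$\dim(V_a+V_y+V_c)\le1+\varepsilon$. Assign to $N_{j-1}(c)$ an extension of $W$
of dimension $1$ that is clear of $V_a+V_y$.

We will use only $N=N_{q-1}$, for which $s_{q-1}=1-\varepsilon$.

\emph{Step 2: the system.}
Take a rooted tree of depth $m$, in which each internal node $a$ has one child
$x_v$ for each $v\in E$. Its nodes are elements of $\cS'$. For each leaf $z$,
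add the pair $(z,\{o\})$, where $o$ is the root. At each internal node $a$, add
$\mathrm{flat}(ax_E)$. At the same node, for every pair $(v,T)$ of $\cS$, add a
new element $w$ with
\begin{equation}
\mathrm{flat}(ax_vw)\qquad\text{and the pair }(N(w),\,ax_T).\label{eq:w}
\end{equation}

\emph{Step 3: proof of 2).}
Suppose each internal node $a$ had a child with $f(x_v|a)<\eta$. Following such
children would lead to a leaf $z$ with $f(z|o)<m\eta=1$. So some internal node
$a$ has $f(x_v|a)\ge\eta$ for all $v$. At this node,
$f(x_E|a)\le\varepsilon=b\eta$. By \eqref{eq:w}, $f(x_vw|a)\le\varepsilon$ and
$f(w|ax_T)\ge\varepsilon$. Hence
\[
f(x_v|ax_T)=f(x_vw|ax_T)-f(w|ax_Tx_v)
\ge\varepsilon-f(w|ax_v)\ge f(x_v|a)\ge\eta.
\]

\emph{Step 4: proof of 1).}
Choose $V_o$ arbitrarily. At depth $i$ we maintain $V_a=R_a\oplus D_a$, where
$R_a\subseteq V_o$ has dimension $1-i\eta$ and $D_a$ is clear of $V_o$. At depth
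$m$ this satisfies the pairs of the leaves.

Let $a$ be an internal node. Since $\dim(V_a+V_o)\le2$, there is a subspace $H$
of dimension $\varepsilon=b\eta$ clear of $V_a+V_o$. Place in $H$ a copy
$(H_v)_{v\in E}$ of the given solution, with $\dim H_v=\eta$. Choose
$R\subseteq R_a$ of codimension $\eta$ and set
\[
V_{x_v}=R\oplus(D_a\oplus H_v).
\]
This maintains the invariant and satisfies $\mathrm{flat}(ax_E)$.

For a pair $(v,T)$, the subspace $H_v$ is clear of $V_a+H_T$, which has
dimension at most $1+\varepsilon$. Extend it to subspaces
$H_v\subseteq H'\subseteq H''$ of dimensions $\varepsilon$ and $1$, both clear
of $V_a+H_T$. Let $V_w$ be the sum of $H'$ and a subspace of $V_a$ of dimension
$1-\varepsilon$, and let $V_{N(w)}=H''$. Then $V_a+V_{x_v}+V_w=V_a+H'$ and
$\dim(V_w+H'')\le2-\varepsilon$. By Step 1, all pairs added in \eqref{eq:w} can
be satisfied.
\end{IEEEproof}

\begin{cor}\label{cor:three}
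From an instance one can compute a system $\cS_3$ that has a linear solution in
rank $3$ over every field if the instance is positive, and no almost entropic
solution in rank $3$ if it is negative.
\end{cor}

\begin{IEEEproof}
On the ground set of Section \ref{sec:word}, take the pairs
$(u,B_I\setminus u)$ for all $I\in\mathcal I$ and $u\in B_I$. Enforce each
condition $v\preceq I$ in rank $9$, using $B=B_I$. The solutions of this system
in rank $9$ are exactly the realizations of the configuration. Apply Proposition
\ref{prop:rank} with $b=9$ and $r=3$, and then Propositions \ref{prop:pos} and
\ref{prop:neg}.
\end{IEEEproof}

\section{Construction of the Networks}\label{sec:hard}

Call a vector of rates \emph{hard} if from an instance one can compute a network
that has a linear solution with these rates over every infinite field when the
instance is positive, and no entropic solution with these rates when it is
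negative. By Proposition \ref{prop:insep}, Theorem \ref{thm:net}.2 follows once
we show that $(r,\ldots,r)$ is hard for $(k-1)r>1$.

We describe networks by signals and receivers. A \emph{signal computed from} a
list of earlier signals and messages is an edge leaving a new node with these
inputs. The head of that edge forwards it to every node where it is used. A
\emph{free} signal is computed from all the messages. A \emph{receiver}
$M\preceq T$ is a node with inputs $T$ that demands $M$. A forwarded copy is
determined by the signal itself, so all these relations hold for the signals in
every entropic solution.

\subsection{Messages of Rates One and Two}

\begin{prop}\label{prop:onetwo}
The rate vectors $(1,2)$, $(1,1,1)$ and $(2,2)$ are hard.
\end{prop}

\begin{IEEEproof}
Let the messages $X,Y$ have rates $1,2$. Each element of $\cS_3$ becomes a free
signal. For each pair $(v,T)$, add free signals $p,p'$ and the receivers
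\begin{equation}
X\preceq pp'v,\qquad Y\preceq pp'v,\qquad X\preceq pY.\label{eq:a1}
\end{equation}
For each $t\in T$, add a signal $u$ computed from $tp$, a signal $u'$ computed
from $pp'$, free signals $y,z$, and the receivers
\begin{equation}
Y\preceq uy,\quad Y\preceq u'y,\quad Y\preceq Xzy,\quad
X\preceq zu,\quad X\preceq zu'.\label{eq:a2}
\end{equation}

Let $h$ be an entropic solution. The first two receivers in \eqref{eq:a2} give
$uu'\preceq Y$ and $h(u)=h(u')=1$. The third gives $h(Xz)=2$, and then the last
two give $uu'\preceq Xz$. Thus $h(Xuu')\le2$. Since
$h(X|uu')\ge h(X|Y)=1$, we get $h(uu')=1$, so $u\preceq u'\preceq pp'$.

By \eqref{eq:a1}, $h(p|u)\ge h(p|Y)=1$. Hence $h(pu)=2\ge h(tp)=h(tpu)$, and so
$t\preceq pu\preceq pp'$. It follows that $h(v|T)\ge h(v|pp')\ge1$. The total
rank is $3$, so $h$ solves $\cS_3$ in rank $3$.

Conversely, take a linear solution of $\cS_3$. For each pair, choose a
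complement $H\supseteq V_T$ of $V_v$, and generic subspaces $p,p'\subseteq H$ of
dimension $1$. Then $p+p'=p+V_t=H$ for all $t\in T$. Now choose $Y$ generic of
dimension $2$, so that it is a complement of every $p$, and let $X$ be a
complement of $Y$. Put $u=u'=H\cap Y$, let $y$ be a complement of $u$ in $Y$,
and let $z$ be generic of dimension $1$ in $X\oplus u$. All receivers are
satisfied. By Corollary \ref{cor:three}, $(1,2)$ is hard.

For $(1,1,1)$, replace $Y$ by two messages that are always accessed and demanded
together. For $(2,2)$, add signals $a,a'$ computed from $X$ and a receiver
$X\preceq aa'$, and give $a$ to all the original nodes. In an entropic solution
$h(a)=1$, so contracting $a$ gives a solution of the original network with rates
$(1,2)$. A linear solution with rates $(1,2)$ extends by letting $a$ be a new
summand of $X$.
\end{IEEEproof}

\subsection{Two Messages of Equal Rate}

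For other rates, edges have the wrong size to serve as elements of $\cS_3$. We
instead build the system inside $Y$, and use $X$ to impose upper bounds on ranks.

\begin{prop}\label{prop:frac}
The rate vector $(r,r)$ is hard for every rational $r>1$.
\end{prop}

\begin{IEEEproof}
We may assume $r\ne2$. Let $q$ be the denominator of $r$, and put
\[
\ell=\lfloor r\rfloor,\qquad c=\ell+1-r,\qquad\gamma=1/q.
\]
Then $\gamma\le c\le1$ and $c+2\gamma\le r$. The last inequality follows from
$r\ge3$ if $r$ is an integer, and from $r\ge\ell+\gamma$ otherwise.

Every node that computes a signal will have access to $X$. For an entropic
solution $h$, write $g=h(\cdot|X)$. It has total rank $r$.

To specify a linear solution, we assign to each signal $z$ a subspace
$\bar z\subseteq Y$ of dimension at most $1$. For a signal that is not free,
$\bar z$ must lie in the sum of the subspaces assigned to its input signals. We
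then take $z$ generic of dimension $1$ in $X\oplus\bar z$, so that
$X+z=X\oplus\bar z$. For a set $T$ of signals, put
$\bar T=\sum_{z\in T}\bar z$.

\emph{Step 1: two tests.}
The test $\mathrm{span}(T)$ is the receiver $Y\preceq XT$. It forces $g(T)=r$,
and is satisfied if $\bar T=Y$.

For distinct signals $z,z'$, the test $\mathrm{pair}(z,z')$ is the receiver
$X\preceq Azz'$, where $A$ consists of $\ell-1$ new signals computed from $X$.
It forces
\[
g(zz')\le\ell+1-r=c.
\]
It is satisfied if $\dim(\bar z+\bar z')\le c$. Indeed, \eqref{eq:generic} gives
$\dim(A+z)=\ell$, and then
\[
\dim(A+z+z')=\min\{\ell+1,\;r+\dim(\bar z+\bar z')\}=r+\dim(\bar z+\bar z').
\]
So $A+z+z'=X\oplus(\bar z+\bar z')$. Each such requirement is a nonempty open
condition on a product of Grassmannians, so they can all be met together.

\emph{Step 2: sets of bounded rank.}
For each $t\in\gamma\mathbb Z\cap[0,r)$, we construct a subnetwork with a set
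$Z_t$ of signals, such that $g(Z_t)\le t$ always, and $\bar Z_t$ can be any
subspace of $Y$ of dimension $t$. For an integer $t$, take $t$ free signals. We
now pass from $t$ to $t+c$ modulo $r$.

If $t+c<r$, adjoin to $Z_t$ a free signal $z$, and add $\mathrm{pair}(z,z')$ for
another free signal $z'$. Both properties follow, taking $\bar z'=0$.

If $t+c\ge r$, the new set consists of one signal $e$ computed from $Z_t$ and
$X$. Add a free signal $z$, with $\mathrm{pair}(e,z)$ and
$\mathrm{span}(Z_tz)$. By submodularity,
\[
g(e)\le g(Z_te)+g(ez)-g(Z_tez)\le t+c-r.
\]
Given any $\bar e$ of dimension $t+c-r$, choose $\bar Z_t\supseteq\bar e$ of
dimension $t$. Let $\bar z$ be the sum of $\bar e$ and a complement of
$\bar Z_t$. It has dimension $c$, and both tests are satisfied.

Every $t\in\gamma\mathbb Z$ is congruent modulo $r$ to a nonnegative integer.
Since $\ell+1\equiv c$, it is congruent to $i+jc$ for integers $0\le i\le\ell$
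and $j\ge0$. So all values of $t$ are reached.

For $t\in\gamma\mathbb Z\cap(0,r]$, let $\mathrm{low}(T,t)$ be
$\mathrm{span}(TZ_{r-t})$, with a new copy of the subnetwork. It forces
$g(T)\ge t$, and can be satisfied if $\dim\bar T\ge t$. For $t=0$ it is the
empty test.

\emph{Step 3: the network.}
Take a free signal $C$ with $\mathrm{low}(C,c-\gamma)$. A \emph{point} is a
signal $z$ with the tests $\mathrm{pair}(C,z)$ and $\mathrm{low}(z,c)$. Every
point satisfies
\[
g(z)=c,\qquad g(C|z)=0,\qquad g(z|C)\le\gamma.
\]
Take three free points, and let every element of $\cS_3$ be a point computed
from these three. For each pair $(v,T)$, add free points $p,p'$ and
$\mathrm{low}(pp'v,\,c+2\gamma)$. For each $t\in T$, add a point $t'$ computed
from $pp'$, and $\mathrm{pair}(t,t')$.

In an entropic solution, $g(t|t')=0$, so $g(TC|pp')=0$. Also
$g(pp')\le c+\gamma$. Thus $g(v|TC)\ge g(v|pp')\ge\gamma$. The elements of
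$\cS_3$ have joint rank at most $3\gamma$ given $C$. Hence the almost entropic
polymatroid $g(\cdot|C)/\gamma$ solves $\cS_3$ in rank $3$.

Conversely, scale a linear solution of $\cS_3$ so that its ambient space $V$ has
dimension $3\gamma$. Since $c+2\gamma\le r$, we can embed $\bar C\oplus V$ in
$Y$ with $\dim\bar C=c-\gamma$. For each point, put $\bar z=\bar C\oplus V_z$.
Here the first three points decompose $V$, the subspace
$V_p\oplus V_{p'}\supseteq V_T$ is a complement of $V_v$, and $V_{t'}=V_t$. All
tests can be satisfied. Corollary \ref{cor:three} completes the proof.
\end{IEEEproof}

\subsection{Any Number of Messages}

\begin{IEEEproof}[Proof of Theorem \ref{thm:net}.2]
Let $j\ge0$ be the largest integer with $jr<1$, and put
$c_0=1-jr\in(0,r]$. The hypothesis says that $(k-j-1)r>c_0$. So $k-j\ge2$, and
$k-j\ge3$ if $c_0=r$. Take the network for rate $r/c_0$ from Proposition
\ref{prop:frac} if $c_0<r$, and the network with three messages from Proposition
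\ref{prop:onetwo} if $c_0=r$.

Add a set $Z$ of $j$ new messages, accessible to all existing nodes. Subdivide
each edge by a node that has access to no message and demands all of $Z$. Add
unused messages to reach a total of $k$.

In an entropic solution of rate $r$, the first half $e$ of each subdivided edge
satisfies $Z\preceq e$. So $h(e|Z)\le c_0$, and $h(\cdot|Z)/c_0$ gives an
entropic solution of the original network with rate $r/c_0$. Conversely, scale a
linear solution of that network by $c_0$, and send $Z$ along with every signal.
Thus $(r,\ldots,r)$ is hard.
\end{IEEEproof}

\section{Index Coding}\label{sec:index}

Let $G$ be an undirected graph. Each vertex $v$ wants a message $X_v$ of $m$
symbols, and knows the messages of its neighbors. An index code of rate $n/m$ is
a broadcast of $n$ symbols, computed from all the messages, that lets each
vertex recover its own. The \emph{broadcast rate} $\beta(G)$ is the infimum of
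these rates.

For a nonempty graph, $\beta(G)=1$ if $G$ is complete, and $\beta(G)\ge2$
otherwise. Whether $\beta(G)=2$ can be decided in polynomial time \cite{bkl}. So
every threshold $r\le2$ is decidable in polynomial time.

\begin{thm}\label{thm:index}
For every rational $r>2$, it is undecidable whether an undirected graph $G$
satisfies $\beta(G)\le r$. Moreover, no algorithm that always halts accepts all
graphs having a linear index code of rate $r$ over some finite field, and
rejects all graphs with $\beta(G)>r$.
\end{thm}

An index code gives a polymatroid that is dual to an almost entropic one, so we
first dualize the configuration. We then make its solutions orthogonal, which
allows the side information to be symmetric.

\subsection{The Dual System}

Let $E$ be the ground set of Section \ref{sec:word}, and put $b=|E|-9$. The
system $\cS^*$ has the pairs
\[
(v,\,E\setminus(D\cup v)),
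\]
where either $D=B_I$ and $v\notin B_I$, or $D=I$ and $v\preceq I$ is one of the
conditions \eqref{eq:c1}--\eqref{eq:c3}. Call a linear solution in a Euclidean
space \emph{$\Lambda$-bounded} if
\[
\|\Pi_Tz\|\le\Lambda\|z-\Pi_Tz\|\qquad
\text{for every pair }(v,T)\text{ and all }z\in V_v,
\]
where $\Pi_T$ is the orthogonal projection onto $V_T$.

\begin{prop}\label{prop:dual}
For a positive instance, $\cS^*$ has a $\Lambda$-bounded solution in rank $b$.
For any instance, if $g$ solves $\cS^*$ in rank $b$, then $g(E)=b$, $g(v)=1$ for
all $v$, and
\begin{equation}
g^*(S)=|S|-b+g(E\setminus S)\label{eq:dual}
\end{equation}
is a polymatroid that realizes the configuration.
\end{prop}

\begin{IEEEproof}
Let $Z\subseteq\bigoplus_{v\in E}\mathbb R^n$ be the image of the map
$(\pi_v)_{v\in E}$ from Proposition \ref{prop:pos}. Give the quotient by $Z$ its
Euclidean quotient norm, and let $V_v$ be the image of the summand indexed by
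$v$.

For a pair $(v,T)$ arising from $D$, there is a linear map $F$ with
$\|F\|\le\Lambda$ such that $y_v=Fy_D$ for all $y\in Z$. The map
$y\mapsto y_v-Fy_D$ descends to the quotient, vanishes on $V_T$, and has norm at
most $\sqrt{1+\Lambda^2}$. It sends the image $z\in V_v$ of
$\xi\in\mathbb R^n$ back to $\xi$. Hence
$\|z\|\le\|\xi\|\le\sqrt{1+\Lambda^2}\,\|z-\Pi_Tz\|$, which proves the first
claim.

Now let $g$ be a solution in rank $b$. As in \eqref{eq:enforce}, each set
$E\setminus B_I$, of size $b$, is independent for $g$. These sets cover $E$, so
$g(v)=1$ for all $v$, and $g(E)=b$. It follows that $g^*$ is a polymatroid, with
$g^*(v)\le1$ and $g^*(B_I)=g^*(E)=9$. Thus $B_I$ is independent for $g^*$. For a
condition $v\preceq I$, we have $g^*(v|I)=1-g(v|E\setminus Iv)\le0$.
\end{IEEEproof}

\subsection{Enforcing Independence by Orthogonality}

\begin{prop}\label{prop:orth}
From a system $\cS$ and integers $b\ge2$ and $\Lambda\ge1$, one can compute a
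system $\cS^\circ$ on a larger ground set with the following properties. A
$\Lambda$-bounded solution of $\cS$ in rank $b$ gives an orthogonal solution of
$\cS^\circ$ in rank $b+2$. Every polymatroid solving $\cS^\circ$ in rank $b+2$
restricts to a solution of $\cS$ in rank $b$.
\end{prop}

\begin{IEEEproof}
Start from the ground set $E$ of $\cS$, without its pairs. All relations below
are enforced in rank $b+2$ by \eqref{eq:enforce}. Add elements $s_1,s_2$ and a
set $O$ of $b$ elements, and enforce $v\preceq O$ for all $v\in E$. This gives
$f(E)\le b$.

Let $K=4\Lambda^2$. For each pair $(v,T)$ of $\cS$, add a set $P$ of $b-1$
elements, and enforce $t\preceq P$ for $t\in T$. Put $v_0=v$. For
$i=0,\ldots,K-1$, add new elements $p^\pm,q^\pm,c^\pm,d^\pm,v_{i+1}$, and
enforce, for both signs,
\begin{equation}
p^\pm\preceq v_is_1,\quad q^\pm\preceq Ps_1,\quad c^\pm\preceq p^\pm q^\pm,\quad
d^\pm\preceq c^\pm s_2,\quad v_{i+1}\preceq d^+d^-.\label{eq:orth}
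\end{equation}
Finally add the pair $(v_K,Ps_1s_2)$. In any solution, $v_K\preceq vPs_1s_2$.
Therefore
\[
f(v|T)\ge f(v|Ps_1s_2)\ge f(v_K|Ps_1s_2)\ge1.
\]

Now take a $\Lambda$-bounded solution in a space $V$. Adjoin orthogonal summands
$V_{s_1},V_{s_2}$, and let $O$ index an orthogonal decomposition of $V$. For a
pair $(v,T)$, let $W$ be the orthogonal complement of $V_T$ in $V_T+V_v$. Let
$P$ index an orthogonal decomposition of the orthogonal complement of $W$ in
$V$. Then $V_v=\{\xi+L\xi:\xi\in W\}$ for a linear map $L:W\to V_P$ with
$\|L\|\le\Lambda$.

We shrink $L$ to zero in $K$ steps. At step $i$, put
\[
\lambda=1-i/K,\qquad\lambda'=\lambda-1/K,\qquad\mu=\sqrt{\lambda/K}.
\]
Choose $L_1:W\to V_{s_1}$ and $L_2:W\to V_{s_2}$ with
\[
L_1^*L_1=L^*L,\qquad L_2^*L_2=\mathrm{id}+(\lambda'^2-4\mu^2)L^*L.
\]
The last operator is positive semidefinite because $4\mu^2\Lambda^2\le1$. Assign
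to the elements the images of the following maps on $W$:
\begin{align*}
v_i&:\ \mathrm{id}+\lambda L,&
p^\pm&:\ \mathrm{id}+\lambda L\pm\mu L_1,&
q^\pm&:\ -L/K\pm\mu L_1,\\
v_{i+1}&:\ \mathrm{id}+\lambda'L,&
c^\pm&:\ \mathrm{id}+\lambda'L\pm2\mu L_1,&
d^\pm&:\ \mathrm{id}+\lambda'L\pm2\mu L_1\pm L_2.
\end{align*}
The choice of $\mu$ makes the images for $p^\pm$ and $q^\pm$ orthogonal, with
equal signs. The choice of $L_2$ makes those for $d^+$ and $d^-$ orthogonal. The
map for $c^\pm$ is the sum of those for $p^\pm$ and $q^\pm$, and the map for
$v_{i+1}$ is the average of those for $d^+$ and $d^-$.

All images have dimension $1$, except possibly those for $q^\pm$. Enlarge these
to dimension $1$ within $(V_P\oplus V_{s_1})\cap V_{p^\pm}^\perp$, which has
dimension at least $b-1$. Each right hand side in \eqref{eq:orth} is now an
orthogonal family whose sum contains the left hand side. Also $V_{v_K}=W$. This
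gives an orthogonal solution.
\end{IEEEproof}

\subsection{The Graph}

We need a theorem of Mat\'u\v{s} and Csirmaz \cite{mc}: if a polymatroid $h$ on
$E$ is almost entropic, then so is its tight part
\begin{equation}
S\mapsto h(S)-\sum_{v\in S}h(v|E\setminus v).\label{eq:tight}
\end{equation}

\begin{IEEEproof}[Proof of Theorem \ref{thm:index}]
Given an instance, apply Proposition \ref{prop:orth} to $\cS^*$, and then
Proposition \ref{prop:rank} to pass from rank $b+2$ to rank $r$. Let $\cS'$ be
the resulting system, with ground set $E'$. Define $G$ on $E'$ by deleting from
the complete graph every edge $vt$ such that $t\in T$ for some pair $(v,T)$ of
$\cS'$.

Suppose the instance is positive. Then $\cS'$ has an orthogonal solution in rank
$r$. Orthogonality is symmetric, so each $V_v$ is orthogonal to the sum of the
subspaces of its non-neighbors. Identify each message space with $V_v$ and
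broadcast $\sum_vX_v$. Every vertex can decode, so this is a real linear code of
rate $r$. The entries of its encoding and decoding matrices generate a nonzero
finitely generated commutative ring. The quotient by a maximal ideal is a finite
field, over which the same decoding identities hold.

Now suppose $\beta(G)\le r$. Take codes whose rates tend to $\beta(G)$, with
independent uniform messages and broadcast $Y$. Normalize entropies so that each
message has entropy $1$, and pass to a subsequence on which all of them
converge. Put
\[
f(S)=\lim H(Y|X_{E'\setminus S}).
\]
This is a polymatroid, because the messages are independent and determine $Y$.
We have $f(E')\le r$. For a pair $(v,T)$, all neighbors of $v$ lie outside $T$,
so
\[
f(v|T)=\lim I(X_v;Y|X_{E'\setminus Tv})=1.
\]
Thus $f$ solves $\cS'$ in rank $r$. By Propositions \ref{prop:rank} and
\ref{prop:orth}, there are $a$, $(x_v)_{v\in E}$ and $\eta>0$ such that
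$g(S)=f(x_S|a)/\eta$ solves $\cS^*$ in rank $b$.

Let $R=E'\setminus(a\cup x_E)$. The polymatroid on $E$ given by
\[
h(S)=\lim H(X_{x_S}|Y,X_R)=|S|-f(ax_E)+f(ax_{E\setminus S})
\]
is almost entropic. By Proposition \ref{prop:dual}, it equals
$(1-\eta)|S|+\eta g^*(S)$, and $g^*(v|E\setminus v)=1-g(v)=0$. So its tight part
\eqref{eq:tight} is $\eta g^*$. Hence $g^*$ is an almost entropic realization of
the configuration, and the instance is not negative by Proposition
\ref{prop:neg}. The theorem follows from Proposition \ref{prop:insep}.
\end{IEEEproof}

\begin{rem}
By Fano's inequality, codes with vanishing error probability give limiting
polymatroids with the same properties. Theorems \ref{thm:net} and
\ref{thm:index} therefore also hold when the capacity and the broadcast rate are
defined with vanishing error.
\end{rem}

\begin{thebibliography}{99}

\bibitem{acly}
R.~Ahlswede, N.~Cai, S.-Y.~R. Li, and R.~W. Yeung, ``Network information flow,''
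\emph{IEEE Trans. Inf. Theory}, vol.~46, no.~4, 2000.

\bibitem{lyc}
S.-Y.~R. Li, R.~W. Yeung, and N.~Cai, ``Linear network coding,''
\emph{IEEE Trans. Inf. Theory}, vol.~49, no.~2, 2003.

\bibitem{wangshroff}
C.-C. Wang and N.~B. Shroff, ``Pairwise intersession network coding on directed
networks,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~8, 2010.

\bibitem{song}
W.~Song, K.~Cai, R.~Feng, and C.~Yuen, ``The complexity of network coding with
two unit-rate multicast sessions,'' \emph{IEEE Trans. Inf. Theory}, vol.~59,
no.~9, 2013.

\bibitem{li}
C.~T. Li, ``Undecidability of network coding, conditional information
inequalities, and conditional independence implication,'' arXiv:2205.11461,
2022.

\bibitem{changrant}
T.~Chan and A.~Grant, ``Mission impossible: Computing the network coding
capacity region,'' arXiv:0802.0030, 2008.

\bibitem{kamath}
S.~Kamath, V.~Anantharam, D.~Tse, and C.-C. Wang, ``The two-unicast problem,''
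\emph{IEEE Trans. Inf. Theory}, vol.~64, no.~5, 2018.

\bibitem{baryossef}
Z.~Bar-Yossef, Y.~Birk, T.~S. Jayram, and T.~Kol, ``Index coding with side
information,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~3, 2011.

\bibitem{bkl}
A.~Blasiak, R.~Kleinberg, and E.~Lubetzky, ``Broadcasting with side information:
Bounding and approximating the broadcast rate,'' \emph{IEEE Trans. Inf. Theory},
vol.~59, no.~9, 2013.

\bibitem{chen}
R.~Chen, ``Undecidability of bag query containment and unconditional linear
information inequalities,'' arXiv:2612.24918, 2026.

\bibitem{ky}
L.~K\"uhne and G.~Yashfe, ``On entropic and almost multilinear representability
of matroids,'' arXiv:2206.03465, 2022.

\bibitem{yashfe}
G.~Yashfe, ``On the recognition problem for limits of entropy functions,''
arXiv:2509.06302, 2025.

\bibitem{dioph}
``Diophantus strikes back: Undecidability of bag containment,''
arXiv:2612.33121, 2026.

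\bibitem{maleki}
H.~Maleki, V.~R. Cadambe, and S.~A. Jafar, ``Index coding: An interference
alignment perspective,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~9, 2014.

\bibitem{rouayheb}
S.~El~Rouayheb, A.~Sprintson, and C.~Georghiades, ``On the index coding problem
and its relation to network coding and matroid theory,'' \emph{IEEE Trans. Inf.
Theory}, vol.~56, no.~7, 2010.

\bibitem{ks}
S.~Kochen and E.~P. Specker, ``The problem of hidden variables in quantum
mechanics,'' \emph{J. Math. Mech.}, vol.~17, 1967.

\bibitem{zy}
Z.~Zhang and R.~W. Yeung, ``A non-Shannon-type conditional inequality of
information quantities,'' \emph{IEEE Trans. Inf. Theory}, vol.~43, no.~6, 1997.

\bibitem{dfz}
R.~Dougherty, C.~Freiling, and K.~Zeger, ``Unachievability of network coding
capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, no.~6, 2006.

\bibitem{kms}
O.~Kharlampovich, A.~Myasnikov, and M.~Sapir, ``Algorithmically complex
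residually finite groups,'' \emph{Bull. Math. Sci.}, vol.~7, 2017.

\bibitem{mc}
F.~Mat\'u\v{s} and L.~Csirmaz, ``Entropy region and convolution,''
\emph{IEEE Trans. Inf. Theory}, vol.~62, no.~11, 2016.

\end{thebibliography}
\end{document}
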